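\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Cr}{C^\ast_{red}}
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Free unitaries in the $C^\ast$-algebras\\ of groups without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for $m\ge 2$ and every large enough odd $n$, the reduced $C^\ast$-algebra of the free Burnside group $B(m,n)$ contains two freely independent Haar unitaries. Hence it contains the reduced $C^\ast$-algebra of the free group $F_2$, and the von Neumann algebra of $B(m,n)$ contains $L(F_2)$. This solves the operator algebraic Day--von Neumann problem for these groups. We obtain the same conclusion for certain Tarski monsters, including some with property (T). Both results follow from a criterion involving only the number of simple cycles in a Cayley graph.
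\end{abstract}

\tableofcontents

\section{Introduction}

The Day--von Neumann problem asked whether free subgroups are the only obstruction to amenability. The first counterexamples were Olshanskii's Tarski monsters \cite{Ols80}, all of whose proper subgroups are cyclic. Adyan \cite{A} then showed that the free Burnside groups $B(m,n)$ of rank $m\ge2$ and large odd exponent $n$ are also non-amenable. The purpose of this paper is to show that the operator algebras of groups of both kinds can nevertheless contain the operator algebras of a free group.

Let $G$ be a group. We identify its elements with the operators of left translation on $\ell^2(G)$. They generate the \emph{reduced $C^\ast$-algebra} $\Cr(G)$ and the \emph{von Neumann algebra} $L(G)$. Both algebras carry the faithful trace $\tau(a)=\langle a\delta_1,\delta_1\rangle$. Two unitaries $u_1,u_2$ form a \emph{free Haar pair} if $\tau(w(u_1,u_2))=0$ for every non-trivial element $w$ of the free group $F_2$. A free Haar pair in $\Cr(G)$ gives unital trace preserving embeddings
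\[
\Cr(F_2)\hookrightarrow \Cr(G)\qquad\text{and}\qquad L(F_2)\hookrightarrow L(G).
\]

The operator algebraic form of the Day--von Neumann problem asks whether a non-amenable $\mathrm{II}_1$ factor has to contain $L(F_2)$. Its basic test cases are the following.

\begin{q}\label{Q}
Let $G$ be a free Burnside group of large odd exponent or a Tarski monster.
\begin{enumerate}
\item[(a)] Does $L(G)$ contain $L(F_2)$?
\item[(b)] Does $\Cr(G)$ contain $\Cr(F_2)$?
\end{enumerate}
\end{q}

The main earlier result in this direction is due to Gaboriau and Lyons \cite{GL}. Using percolation, they proved that $L(H\wr G)$ contains $L(F_2)$ whenever $H$ is infinite and $G$ is non-amenable; see \cite{BHI} for an extension to equivalence relations. This method needs the independent random variables supplied by the base of the wreath product, and it does not produce elements of the $C^\ast$-algebra. It does not apply to the groups in Question \ref{Q}, where centralizers of non-trivial elements are cyclic.

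Several weaker forms of freeness are known for $B(m,n)$. Olshanskii and Osin \cite{OO} proved that $\Cr(B(m,n))$ is simple and has unique trace, replacing the free subgroups of the classical argument by subgroups with small spectral radius. Cascioli \cite{Cas} recently proved that this algebra is selfless, which provides a free Haar pair in its norm ultrapower. Freeness in an ultrapower, however, need not descend to the algebra. For instance, the tracial ultrapower of every $\mathrm{II}_1$ factor, including the hyperfinite one, contains $L(F_2)$ \cite{Pop}.

\paragraph{Main results.} For free Burnside groups, we answer both parts of Question \ref{Q} affirmatively.

\begin{thm}\label{main1}
Let $m\ge 2$ and let $n$ be a large enough odd number. Then $\Cr(B(m,n))$ contains a free Haar pair. In particular, $\Cr(F_2)$ embeds in $\Cr(B(m,n))$ and $L(F_2)$ embeds in $L(B(m,n))$.
\end{thm}

The conclusion passes to every group containing $B(2,n)$. Examples include all non-cyclic subgroups of $B(m,n)$ \cite{Iva} and the finitely presented torsion-by-cyclic groups of Olshanskii and Sapir \cite{OS}. We know of no earlier example of a group without non-cyclic free subgroups whose reduced $C^\ast$-algebra contains $\Cr(F_2)$. Our second theorem provides torsion free examples.

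\begin{thm}\label{main2}
Every non-cyclic torsion free hyperbolic group has a torsion free quotient $G$ such that all proper subgroups of $G$ are cyclic and $\Cr(G)$ contains a free Haar pair.
\end{thm}

Starting from a hyperbolic group with property (T), we get such a Tarski monster with property (T).

Both theorems are deduced from a criterion valid for all groups. Throughout the paper, a generating set $S$ is finite, satisfies $S=S^{-1}$, and does not contain $1$. For $k\ge3$, let $c_k(G,S)$ be the number of words of length $k$ over $S$ that represent $1$ while none of their proper non-empty subwords do. Thus $c_k(G,S)$ counts the oriented simple cycles of length $k$ through a vertex of the Cayley graph. The growth of these numbers also plays a role in percolation theory \cite{Lyo}.

\begin{thm}\label{crit}
Let $S$ be a generating set of a group $G$ with $N=|S|\ge 10^{26}$, and suppose that
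\begin{equation}\label{few}
c_k(G,S)\le \big(10^{-6}\sqrt N\big)^k\qquad\text{for all } k\ge3.
\end{equation}
\begin{enumerate}
\item[(a)] Write $S=S_1\sqcup S_2$, where $S_i=S_i^{-1}$ and $|S_i|\ge N/4$. The unital $C^\ast$-algebra generated by $\sum_{s\in S_1}s$ and $\sum_{s\in S_2}s$ is generated by two free semicircular elements. It contains a free Haar pair, and its weak closure is isomorphic to $L(F_2)$.
\item[(b)] The adjacency operator $\sum_{s\in S}s$ has purely absolutely continuous spectrum. Its spectral measure with respect to $\tau$ is supported on an interval $[a,b]$ and has density $h(t)\sqrt{(t-a)(b-t)}$, where $h$ is positive and real analytic on $[a,b]$.
\end{enumerate}
\end{thm}

We shall see that the standard generators of $B(m,n)$ satisfy (\ref{few}) when $m$ is large. In this case $L(F_2)$ is generated by two explicit elements of the integral group ring. Applying Laplace's method to the density in (b), we also get a local limit theorem of the form known for hyperbolic groups \cite{Gou}.

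\begin{cor}\label{llt}
Let $m$ be finite and large enough, and let $n$ be large enough and odd. The simple random walk on $B(m,n)$ has purely absolutely continuous spectrum. Its return probabilities satisfy $p_{2k}\sim C\rho^{2k}k^{-3/2}$, where $\rho$ is the spectral radius and $C>0$.
\end{cor}

We make no claim about arbitrary non-amenable groups, and we have not tried to optimize any constants.

\paragraph{Structure of the paper and advice to the reader.}
Theorem \ref{crit} is proved in Section 2. We show that (\ref{few}) forces the higher free cumulants of the normalized sums of generators to be exponentially small. An analytic change of variables, in the spirit of the free transport of Guionnet and Shlyakhtenko \cite{GS}, then removes all these cumulants at once. In Section 2.4 we reduce (\ref{few}) to a bound on the number of quasi-geodesics with given endpoints.

This bound is established for free Burnside groups in Section 3, using the diagrams of \cite{book}, and for limits of hyperbolic groups in Section 4, using \cite{Ols93}. These two sections contain no analysis and do not depend on each other. From Section 2 they need only the definitions and the statement in Section 2.4.

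\section{Freeness and Cayley graphs with few cycles}

\subsection{Analytic preliminaries}

Let $\tau$ be a faithful tracial state on a unital $C^\ast$-algebra. We write $NC(\ell)$ for the set of non-crossing partitions of $\{1,\dots,\ell\}$; it has at most $4^\ell$ elements. The \emph{free cumulants} are the multilinear forms $\kappa$ determined by
\[
\tau(a_1\cdots a_\ell)=\sum_{\pi\in NC(\ell)}\kappa_\pi(a_1,\dots,a_\ell).
\]
Here $\kappa_\pi$ is the product, over the blocks of $\pi$, of the cumulants of the corresponding subsequences. The product $\tau_\pi$ of moments is defined in the same way. We use the following standard facts; see \cite[Lectures 10 and 11]{NS}.

\begin{enumerate}
\item[(K1)] $\kappa(a_1,\dots,a_\ell)$ is a linear combination of the numbers $\tau_\pi(a_1,\dots,a_\ell)$, $\pi\in NC(\ell)$, with coefficients of absolute value at most $4^\ell$.
\item[(K2)] Cumulants are invariant under cyclic permutations of the arguments, and $\kappa(a_\ell^\ast,\dots,a_1^\ast)=\overline{\kappa(a_1,\dots,a_\ell)}$.
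\item[(K3)] A cumulant with at least two arguments vanishes if one of them is $1$.
\item[(K4)] (Krawczyk--Speicher.) The cumulant $\kappa(a_1,\dots,a_{i-1},a_i\cdots a_j,a_{j+1},\dots,a_\ell)$ is the sum of $\kappa_\pi(a_1,\dots,a_\ell)$ over those $\pi\in NC(\ell)$ all of whose blocks meet the interval $[i,j]$.
\end{enumerate}

Self-adjoint elements $y_1,\dots,y_d$ form a \emph{semicircular system} if $\kappa(y_i,y_j)=\delta_{ij}$ and all their other cumulants vanish. Such elements are freely independent and have the semicircle distribution on $[-2,2]$. If $\Phi$ is its distribution function, the unitaries $\exp(2\pi \mathrm i\,\Phi(y_1))$ and $\exp(2\pi \mathrm i\,\Phi(y_2))$ form a free Haar pair. They generate the same von Neumann algebra as $y_1$ and $y_2$.

Let $X=(X_1,\dots,X_d)$ be non-commuting self-adjoint variables. For a word $w=i_1\dots i_\ell$ over $\{1,\dots,d\}$, put $X_w=X_{i_1}\cdots X_{i_\ell}$ and $\bar w=i_\ell\dots i_1$. Define
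\[
\partial_iX_w=\sum_{w=w'iw''}X_{w'}\otimes X_{w''}.
\]
Let $\PP_R$ be the Banach $\ast$-algebra of power series $Q=\sum q_wX_w$ with finite norm $\|Q\|_R=\sum|q_w|R^{|w|}$. The norm of a tuple is the maximum of the norms of its entries. If $F$ is a $d$-tuple with $\|F\|_r\le R$, the substitution $Q\mapsto Q(F)$ is a contractive homomorphism $\PP_R\to\PP_r$. Since $k7^{k-1}\le 8^k$, we have
\begin{equation}\label{lip}
\|Q(F)-Q(F')\|_r\le\|Q\|_8\,\|F-F'\|_r\qquad\text{if }\ \|F\|_r,\|F'\|_r\le7.
\end{equation}

\subsection{Tuples with exponentially small cumulants}

Our analytic tool is a version of the theorem of Guionnet and Shlyakhtenko \cite{GS} in which the hypothesis concerns cumulants instead of conjugate variables. For $d=1$ it is related to the superconvergence theorem of \cite{BV}.

\begin{prop}\label{transport}
Let $x_1,\dots,x_d$ be self-adjoint elements such that $\tau(x_i)=0$, $\tau(x_ix_j)=\delta_{ij}$, and
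\[
|\kappa(x_{i_1},\dots,x_{i_\ell})|\le(200d)^{-\ell}\qquad\text{whenever }\ell\ge3.
\]
Then $C^\ast(1,x_1,\dots,x_d)$ contains a semicircular system $y=(y_1,\dots,y_d)$ such that $x=F(y)$ for some self-adjoint tuple $F\in\PP_6^d$ with $\|F-X\|_6\le1/2$.
\end{prop}

We first connect the distribution of $x$ to the semicircular one. For $w=i_1\dots i_\ell$, write $\kappa(w)=\kappa(x_{i_1},\dots,x_{i_\ell})$. For a complex number $t$ with $|t|\le2$, let $\kappa^t(w)=t^\ell\kappa(w)$ if $\ell\ge3$, and let $\kappa^t(w)=\kappa(w)$ if $\ell\le2$. Define
\[
\tau_t(X_w)=\sum_{\pi\in NC(\ell)}\kappa^t_\pi(w),\qquad \tau_t(1)=1.
\]
Since $|\kappa^t(w)|\le1$, the functional $\tau_t$ is contractive on $\PP_4$. By (K2) it is tracial, and it is hermitian for real $t$. Observe that $\tau_1$ is the distribution of $x$ and $\tau_0$ is that of a semicircular system. As $\tau$ is faithful, the bound on the moments gives $\|x_i\|\le4$.

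\begin{lem}\label{conj}
There is a smooth path of self-adjoint tuples $V^t\in\PP_8^d$, $0\le t\le1$, such that $\|V^t\|_8\le1/2$ and, for every $i$ and every polynomial $Q$,
\begin{equation}\label{SD}
\tau_t\big((X_i-tV^t_i)Q\big)=(\tau_t\otimes\tau_t)(\partial_iQ).
\end{equation}
\end{lem}

\begin{proof}
We use the free Appell polynomials (cf.\ \cite{An})
\[
A_v=\sum(-1)^k\,\kappa^t(v|_{I_1})\cdots\kappa^t(v|_{I_k})\,X_{v\setminus(I_1\cup\dots\cup I_k)}.
\]
The sum is over all sets $\{I_1,\dots,I_k\}$, $k\ge0$, of disjoint non-empty intervals of positions in the word $v$. These polynomials form a linear basis of the algebra of polynomials. Every letter of $v$ either survives, starts an interval, or continues one, so $\|A_v\|_8\le10^{|v|}$.

By inclusion--exclusion, $\tau_t(A_vA_{\overline{v'}})$ is the sum of $\kappa^t_\pi(v\overline{v'})$ over the non-crossing partitions $\pi$ with no block that is an interval contained in $v$ or in $\overline{v'}$. In such a partition every block meets both words. Therefore
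\begin{equation}\label{gram}
\tau_t(A_vA_{\overline{v'}})=\sum\kappa^t(u_1\bar w_1)\cdots\kappa^t(u_k\bar w_k),
\end{equation}
summed over all pairs of factorizations $v=u_1\dots u_k$ and $v'=w_1\dots w_k$ into non-empty words. In particular, $\tau_t(A_v)=0$ if $v$ is non-empty. The definition also gives $\partial_iA_v=\sum_{v=v'iv''}A_{v'}\otimes A_{v''}$. Hence $(\tau_t\otimes\tau_t)(\partial_iA_v)=\delta_{i,v}$, and we are looking for a series $\Xi_i$ with
\begin{equation}\label{dual}
\tau_t(\Xi_iA_{\bar v})=\delta_{i,v}\qquad\text{for all words }v.
\end{equation}

To invert the matrix (\ref{gram}), we adapt the inversion principle of Carlitz, Scoville, and Vaughan \cite{CSV}. A \emph{move} $(p,u,w)$ replaces an occurrence of a non-empty subword $u$, preceded by exactly $p$ letters, by a non-empty word $w$. Its \emph{size} $|u|+|w|$ is required to be at least $3$, and its \emph{weight} is $\kappa^t(u\bar w)$. A \emph{chain} is a possibly empty sequence of moves performed one after another. Its weight is the product of the weights of its moves. Two consecutive moves $(p,u,w)$ and $(p',u',w')$ form a \emph{descent} if $p'+|u'|\le p$, that is, if the second takes place entirely to the left of the first.

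A factor in (\ref{gram}) with $|u_j|=|w_j|=1$ merely requires that $u_j=w_j$. Performing the other replacements from right to left, we see that (\ref{gram}) is the total weight of the chains from $v$ to $v'$ in which all consecutive pairs of moves are descents. Define
\[
\Xi_i=\sum_c(-1)^{\#c}\,\mathrm{weight}(c)\,A_{v(c)},
\]
where $c$ ranges over the chains \emph{without} descents starting from the one-letter word $i$, $\#c$ is the number of moves, and $v(c)$ is the final word.

To prove convergence, we count such chains $(p_j,u_j,w_j)_j$ of total size $\ell$. There are at most $2^\ell$ choices for the lengths of all $u_j$ and $w_j$, and at most $d^\ell$ choices for the letters of the words $w_j$. The absence of descents means that the positive integers $p_j+|u_1|+\dots+|u_j|$ strictly increase with $j$. They do not exceed $\ell$, because
\[
p_j+|u_j|\le1+\sum_{r<j}(|w_r|-|u_r|).
\]
So there are at most $2^\ell$ choices for the positions. These data determine the chain, and $|v(c)|\le\ell$ if $c$ is non-empty. The empty chain contributes $X_i$. Thus
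\begin{equation}\label{small}
\|\Xi_i-X_i\|_8\le\sum_{\ell\ge3}(4d)^\ell\Big(\frac{|t|}{200d}\Big)^{\ell}10^\ell=\sum_{\ell\ge3}\Big(\frac{|t|}5\Big)^\ell ,
\end{equation}
and $\Xi_i$ is a holomorphic function of $t$ in the disc $|t|<2$.

Now $\tau_t(\Xi_iA_{\bar v})$ is a sum over chains from $i$ to $v$ that are split into an initial part without descents and a terminal part consisting of descents. Each term is the weight of the chain multiplied by $(-1)^j$, where $j$ is the number of moves in the initial part. The sum converges absolutely, since (\ref{gram}) has at most $2^{|v|+|v'|}$ terms. If a non-empty chain admits a splitting, then for some $a\ge0$ its first $a$ consecutive pairs are not descents and all the remaining pairs are. In this case it has exactly two splittings, with $j=a$ and $j=a+1$, and their contributions cancel. Only the empty chain remains, which proves (\ref{dual}).

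Thus $\tau_t(\Xi_iQ)=(\tau_t\otimes\tau_t)(\partial_iQ)$ for all polynomials $Q$. For real $t$ the same holds for $\Xi_i^\ast$, since $\tau_t$ is hermitian and tracial. By (\ref{small}), the tuple with entries $V_i^t=\big(X_i-\frac12(\Xi_i+\Xi_i^\ast)\big)/t$ extends smoothly to $t=0$ and has the required properties.
\end{proof}

The rest of the proof transports the distribution along a flow, as in \cite{OV,DGS}.

\begin{proof}[Proof of Proposition \ref{transport}]
Let $w=i_1\dots i_\ell$. The expression $t\frac d{dt}\tau_t(X_w)$ is the sum of the terms $\kappa_\pi^t(w)$, each multiplied by the number of positions that lie in no two-element block of $\pi$. For a fixed position $j$, the partitions in which $j$ does lie in a two-element block contribute
\[
(\tau_t\otimes\tau_t)\big(\partial_{i_j}(X_{i_{j+1}}\cdots X_{i_\ell}X_{i_1}\cdots X_{i_{j-1}})\big)
\]
to $\tau_t(X_w)$. Using (\ref{SD}), we obtain
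\begin{equation}\label{cont}
\frac d{dt}\tau_t(X_w)=\sum_{j=1}^\ell\tau_t(X_{i_1}\cdots X_{i_{j-1}}V^t_{i_j}X_{i_{j+1}}\cdots X_{i_\ell}).
\end{equation}

By (\ref{lip}) and Picard's theorem, the problem
\[
\frac{d}{dt}F_{t,s}=V^t(F_{t,s}),\qquad F_{s,s}=X
\]
has a self-adjoint solution in $\PP_6^d$ for all $s,t\in[0,1]$, and $\|F_{t,s}-X\|_6\le1/2$. Uniqueness of solutions in $\PP_5^d$ gives $F_{t,s}=F_{t,r}(F_{r,s})$. In $\PP_4^d$ we have $\|F_{r,s}\|_4\le5$ and $F_{r,s}=X+(r-s)V^s+O((r-s)^2)$. Moreover, $\tau_t(X_w)$ is a polynomial in $t$ of degree at most $\ell$, and the absolute values of its coefficients sum to at most $4^\ell$. Hence (\ref{cont}) implies
\begin{equation}\label{taylor}
\big|\tau_r(X_w)-\tau_s(X_w(F_{r,s}))\big|\le C(r-s)^2\ell^25^\ell\le C'(r-s)^26^\ell,
\end{equation}
with constants independent of $r$, $s$, and $w$.

Fix a polynomial $Q$ and put $g(s)=\tau_s(Q(F_{0,s}))$. The series $Q(F_{0,r})$ are uniformly bounded in $\PP_6$. Applying (\ref{taylor}) to their monomials, we get $|g(r)-g(s)|=O((r-s)^2)$. So $g$ is constant, and $\tau_1(Q(F_{0,1}))=\tau_0(Q)$. This means that $y=F_{0,1}(x)$ is a semicircular system. Finally, $x=F_{1,0}(y)$.
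\end{proof}

\subsection{Cumulants of group elements and proof of Theorem \ref{crit}}

In this subsection $w=g_1\dots g_\ell$ is a word over a generating set $S$ of $G$, and $\kappa(w)=\kappa(g_1,\dots,g_\ell)$ is computed in $\Cr(G)$. A partition $\pi\in NC(\ell)$ is \emph{null} if the word read along each of its blocks represents $1$. If such a partition exists, then $w=1$ in $G$. By (K1),
\begin{equation}\label{k16}
|\kappa(w)|\le16^\ell,\qquad\text{and}\qquad\kappa(w)=0\ \text{ unless }w=1\text{ in }G.
\end{equation}

Condition (\ref{few}) says nothing about closed paths that backtrack. These are so numerous that (\ref{k16}) alone is of no use, and the next lemma deals with them. Call a pair of positions $i<j$ a \emph{bridge} of $w$ if $g_ig_j=1$ and $g_{i+1}\cdots g_{j-1}=1$ in $G$.

\begin{lem}\label{sep}
Suppose that $\kappa(w)\ne0$. Let $\mathcal B$ be a non-crossing family of disjoint bridges of $w$, none of which is the set of all positions of $w$. Then there is a null partition in which the two elements of every member of $\mathcal B$ lie in different blocks.
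\end{lem}

\begin{proof}
We argue by induction on $\ell$. If $\mathcal B$ is empty, take the partition with one block. Otherwise choose $\{i,j\}\in\mathcal B$ such that no other member of $\mathcal B$ meets the interval $I=[i,j]$. If $I=[1,\ell]$, then $\ell\ge3$ and this is the only bridge in $\mathcal B$. A cyclic permutation of $w$ turns it into $\{1,2\}$ and preserves both $\kappa(w)$ and null partitions. So we may assume that $I\ne[1,\ell]$.

Since $g_i\cdots g_j=1$, it follows from (K3) and (K4) that the sum of $\kappa_\pi(w)$ over the partitions all of whose blocks meet $I$ is zero. One of the terms is $\kappa(w)\ne0$. Hence there is such a partition $\pi$ with at least two blocks and with $\kappa_\pi(w)\ne0$. It is null by (\ref{k16}).

No block of $\pi$ belongs to $\mathcal B$. Indeed, the only candidate is $\{i,j\}$, and this pair would be crossed by any block that meets both $I$ and its complement. Further, a member of $\mathcal B$ contained in a block of $\pi$ is a bridge of the word read along that block, because the gaps of the block are unions of other blocks and so represent $1$. We can therefore apply the inductive assumption to each block of $\pi$ and the members of $\mathcal B$ contained in it. The resulting partitions of the blocks form a non-crossing refinement of $\pi$ with the desired property.
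\end{proof}

\begin{lem}\label{cum}
Let $N=|S|$ and $0<\delta\le1$. Suppose that $N\ge16\delta^{-4}$ and $c_k(G,S)\le(\delta\sqrt N)^k$ for all $k\ge3$. Then
\[
\sum_{w\in S^\ell}|\kappa(w)|\le(256\,\delta\sqrt N)^\ell\qquad\text{for all }\ell\ge3.
\]
\end{lem}

\begin{proof}
Let $w=1$ in $G$. Delete from $w$ a shortest non-empty subword representing $1$, and repeat until nothing is left. The deleted sets of positions form a partition $\sigma\in NC(\ell)$. Its two-element blocks are bridges, and its other blocks spell simple cycles. It follows that at most $4^\ell N^{\ell/2}$ words of length $\ell$ represent $1$. Consequently the operator $\mu=N^{-1}\sum_{s\in S}s$ satisfies
\[
\|\mu\|=\lim_{k\to\infty}\tau(\mu^{2k})^{1/2k}\le4N^{-1/2}\le\delta^2 .
\]

Now let $\ell\ge3$ and $\kappa(w)\ne0$. By Lemma \ref{sep}, some null partition $\pi$ separates every two-element block of $\sigma$. There are at most $16^\ell$ pairs $(\sigma,\pi)$. In view of (\ref{k16}), it is enough to show that each pair arises from at most $(\delta\sqrt N)^\ell$ words.

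Fix $(\sigma,\pi)$ and let $b$ be the number of two-element blocks of $\sigma$. The larger blocks can be labeled in at most $(\delta\sqrt N)^{\ell-2b}$ ways. Fix their labels, and label the two-element blocks by pairs $(s,s^{-1})$ chosen independently and uniformly. We estimate the probability that $\pi$ is null.

Examine the blocks of $\pi$ one at a time, and reveal the label of a pair when one of its positions is met for the first time. Suppose that $k$ new pairs are met in some block of $\pi$. Each of them has only one position in this block. Given the previous choices, the product along the block is therefore $h_0s_1h_1\cdots s_kh_k$, where $h_0,\dots,h_k\in G$ are fixed and $s_1,\dots,s_k$ are independent and uniform in $S$. This product is trivial with probability
\[
\tau(h_0\mu h_1\cdots\mu h_k)\le\|\mu\|^k\le\delta^{2k}.
\]
So $\pi$ is null with probability at most $\delta^{2b}$. The number of words is at most $(\delta\sqrt N)^{\ell-2b}N^b\delta^{2b}=(\delta\sqrt N)^\ell$.
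\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Put $x_i=|S_i|^{-1/2}\sum_{s\in S_i}s$ for $i=1,2$. These elements are self-adjoint, $\tau(x_i)=0$, and $\tau(x_ix_j)=\delta_{ij}$. By Lemma \ref{cum} with $\delta=10^{-6}$, their cumulants of order $\ell\ge3$ have absolute value at most $(512\delta)^\ell<400^{-\ell}$. Part (a) now follows from Proposition \ref{transport} and the properties of semicircular systems recalled in Section 2.1.

The same argument with $d=1$ gives $N^{-1/2}\sum_{s\in S}s=F(y)$, where $y$ is semicircular and $F$ is a real power series with $\|F-X\|_6\le1/2$. Thus $F$ is analytic near $[-2,2]$ and $|F'-1|\le1/12$ on this interval. A change of variables gives the density in (b). The spectral projection of a set of Lebesgue measure zero has trace zero, and hence vanishes because $\tau$ is faithful on $L(G)$.
\end{proof}

\subsection{From quasi-geodesics to simple cycles}

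For a word $u$ over $S$, let $|u|$ be its length and let $|u|_S$ be the word length of the element it represents.

\begin{defn}
A word is \emph{taut} if each of its subwords $u$ satisfies $|u|\le10|u|_S$. A path in the Cayley graph is \emph{taut} if its label is. We denote by $T_{G,S}(k)$ the maximal number of taut words of length $k$ that represent one and the same element of $G$.
\end{defn}

\begin{prop}\label{taut}
For every $K\ge1$ there is $N_0(K)$ with the following property. If $|S|\ge N_0(K)$ and $T_{G,S}(k)\le K^k$ for all $k$, then $(G,S)$ satisfies the assumptions of Theorem \ref{crit}.
\end{prop}

\begin{proof}
Let $N=|S|$. Since $11/27<1/2$, it suffices to prove that
\begin{equation}\label{ck}
c_k(G,S)\le(12K^2N^{11/27})^k.
\end{equation}
We run a version of Dehn's algorithm on the label of a simple cycle of length $k$. Its state is a pair of words $(U,W)$ such that $U$ is taut and $UW=1$ in $G$. Initially $U$ is empty and $W$ is the given label. At each step we move the first letter of $W$ to the end of $U$. If $U$ ceases to be taut, it has a suffix $u$ with $|u|_S<|u|/10$. In this case we make a \emph{replacement}: we delete $u$ from $U$ and insert a shortest word $u^\circ$ representing the same element at the beginning of $W$. Replacements shorten $UW$, so eventually $W$ is empty. Then $U$ is taut and represents $1$, so it is empty too.

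Let $\ell$ be the number of steps and let $I$ be the number of inserted letters. Then $\ell=k+I=\sum|u|$ and $I=\sum|u^\circ|\le\ell/10$, where the sums are over all replacements. Hence $\ell\le10k/9$ and $I\le k/9$.

Every replacement has $|u|\ge2$. If $|u|=2$, then $u=1$ in $G$, so its letters label mutually inverse edges of the closed path labeled $UW$. A letter of the original word labels the same edge of the Cayley graph for as long as it exists, and a simple cycle has no mutually inverse edges. So one of these two letters was inserted. Therefore at most $I$ replacements have $|u|=2$, and the total number of replacements is at most $(\ell+I)/3\le11k/27$.

Record the number $\ell$, the steps at which replacements occur, and all the lengths $|u|$ and $|u^\circ|$. The number of possible records is at most $\sum_{\ell\le10k/9}8^\ell\le12^k$. Given a record, we run the algorithm backwards from the pair of empty words. The only choice to be made is that of $u$ when $u^\circ$ is known. There are at most $N$ choices for the last letter of $u$. The rest of $u$ is a taut word of known length representing a known element, so there are at most $K^{|u|}$ choices for it. Each record thus comes from at most $N^{11k/27}K^{\ell}$ cycles, and (\ref{ck}) follows.
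\end{proof}

\section{Free Burnside groups}

\subsection{Preliminary information}

In this section $m\ge2$ is finite and $S$ consists of the free generators of $B(m,n)$ and their inverses. Our aim is the following estimate.

\begin{prop}\label{burn}
There is a constant $K$, independent of $m$ and $n$, such that $T_{B(m,n),S}(k)\le K^k$ for all $k$ and all large enough odd $n$.
\end{prop}

We use the graded presentation of $B(m,n)$ from \cite[Chapters 5 and 6]{book}; a convenient summary is given in \cite[Section 3.1]{OO}. Its relators are the words $A^n$, where $A$ ranges over the \emph{periods}. The \emph{rank} of a period is its length, and $G(i)$ denotes the group defined by the relators whose periods have rank at most $i$. In $G(i-1)$, a period of rank $i$ is not conjugate to a shorter word, to another period of rank $i$, or to the inverse of another such period.

Every word representing $1$ labels the boundary of a \emph{reduced} van Kampen diagram. We follow the conventions of \cite{book} on edges of length zero and cells of rank zero, which allow one to cut a diagram along a path. By a \emph{cell} we always mean a cell of positive rank. A cell of rank $i$ has perimeter $ni$. Subpaths of the boundary of a diagram are called \emph{sections}.

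A \emph{contiguity subdiagram} of a cell $\Pi$ to a section $q$ does not contain $\Pi$. It is bounded by two \emph{contiguity arcs} $z\subseteq\partial\Pi$ and $y\subseteq q$ and two \emph{side arcs} joining their ends. Its \emph{degree} is $|z|/|\partial\Pi|$. We shall not need the full definition of this notion or of a \emph{smooth section} of given rank, only the properties listed below.

These properties involve positive parameters $\beta\gg\gamma\gg\e\gg\zeta\gg1/n$, each of which may be taken arbitrarily small compared with the preceding ones \cite[Section 15.1]{book}. We assume that all of them are less than $10^{-3}$, that $\zeta<10^{-35}$, and that $\zeta n\ge1$.

\begin{lem}[\cite{book}]\label{book}
Let $\Delta$ be a reduced diagram.
\begin{enumerate}
\item[(a)] {\rm(Lemmas 15.1 and 19.5.)} An arc of a cell $\Pi$ lying on the boundary of a subdiagram that does not contain $\Pi$ is a smooth section of this subdiagram, of the same rank as $\Pi$. A section labeled by a subword of a power of a period $A$ is smooth if $\Delta$ has no cells of rank $|A|$.
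\item[(b)] {\rm(Theorem 17.1.)} If $q$ is a subpath of a smooth section, then every path in $\Delta$ joining its ends has length at least $(1-\beta)|q|$.
\item[(c)] {\rm(Corollary 17.1.)} $|\partial\Delta|>(1-\beta)|\partial\Pi|$ for every cell $\Pi$ of $\Delta$.
\item[(d)] {\rm(Lemmas 15.3--15.5.)} The side arcs of a contiguity subdiagram of a cell $\Pi$ to a section $q$ are shorter than $\zeta|\partial\Pi|$. If its degree is at least $\e$, its contiguity arcs satisfy $|z|<(1+2\beta)|y|$. If in addition $q$ is smooth of rank $i$, then the rank of $\Pi$ is less than $\zeta i$.
\item[(e)] {\rm(Corollary 16.1.)} Suppose that $\Delta$ has cells and $\partial\Delta$ is divided into at most four sections. Then some cell has disjoint contiguity subdiagrams to these sections, at most one for each section, of total degree greater than $1-\gamma$.
\end{enumerate}
\end{lem}

\begin{lem}\label{periods}
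Let $A$ and $B$ be periods.
\begin{enumerate}
\item[(a)] Every subword of a power of $A$ of length at most $n|A|/3$ is taut.
\item[(b)] If a cyclic shift of $A^{\pm1}$ is equal in $B(m,n)$ to a cyclic shift of $B^{\pm1}$, then $A$ and $B$ are the same period.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $u$ be such a subword. Take a reduced diagram for the equality of $u$ and a shortest word representing the same element. By Lemma \ref{book} (c) it has no cells of rank $|A|$. Parts (a) and (b) of that lemma give $|u|_S\ge(1-\beta)|u|$. The same applies to all subwords of $u$.

(b) Assume that $|A|\le|B|$. A reduced diagram for the given equality has perimeter at most $2|B|$. By Lemma \ref{book} (c), its cells have rank less than $|B|$. So the equality holds in $G(|B|-1)$, and the claim follows from the properties of periods stated above.
\end{proof}

\subsection{Diagrams between two taut sections}

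We say that a section of a diagram $\Delta$ is \emph{taut in $\Delta$} if each of its subpaths is at most $10$ times as long as the distance in $\Delta$ between its ends. This holds for sections with taut labels and, by Lemma \ref{book} (b), for smooth sections. The property is inherited by subpaths and subdiagrams.

The degree $\psi$ of a contiguity subdiagram to a section that is taut in $\Delta$ satisfies
\begin{equation}\label{095}
\psi<0.95.
\end{equation}
Indeed, the ends of its contiguity arc on the section are joined by the two side arcs and the complementary arc of the cell. If $\psi\ge\e$, Lemma \ref{book} (d) therefore gives $\psi<10(1+2\beta)(1-\psi+2\zeta)$.

Put $M=10^4$. The next lemma is a localized relative of \cite[Lemma 17.2]{book} and \cite[Lemma 3.9]{OO}.

\begin{lem}\label{two}
Let the boundary of a reduced diagram $\Delta$ consist of consecutive sections $s_1,p,s_2,t$, where $p$ and $t$ are taut in $\Delta$. Let $v$ be a vertex of $p$ whose distance from $s_i$ along $p$ is at least $M|s_i|$ for $i=1,2$. Then one of the following holds.
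\begin{enumerate}
\item[(a)] The distance in $\Delta$ from $v$ to $t$ is zero.
\item[(b)] Some cell $\Pi$ has contiguity subdiagrams of degree at least $0.01$ to both $p$ and $t$, and the distance along $p$ from $v$ to the contiguity arc on $p$ is at most $M|\partial\Pi|$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on the number of cells. If there are none, the boundary edges are matched in a non-crossing way, matched edges being at distance zero. No two edges of $p$ are matched with each other. Hence the edges of $p$ matched with edges of $s_i$ form a segment of length at most $|s_i|$ adjacent to $s_i$. The remaining edges of $p$ are matched with edges of $t$, and (a) follows.

Otherwise, let $\Pi$ be the cell given by Lemma \ref{book} (e), and let $P=|\partial\Pi|$. Denote its contiguity subdiagrams to $s_1,p,s_2,t$ by $\Gamma_1,\Gamma_p,\Gamma_2,\Gamma_t$. An absent subdiagram is regarded as having degree zero.

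{\bf Case 1.} \emph{The degrees of $\Gamma_1$ and $\Gamma_2$ are at most $0.01$.} By (\ref{095}), the degrees of $\Gamma_p$ and $\Gamma_t$ exceed $1-\gamma-0.02-0.95>0.01$. If $v$ is within $MP$ of the contiguity arc on $p$, we have (b). If not, assume by symmetry that $v$ lies between $s_1$ and this arc. The side arcs of $\Gamma_p$ and $\Gamma_t$ facing $s_1$, together with the arc of $\Pi$ between them, form a path of length less than $P$ from $p$ to $t$. Cut along this path and keep the part containing $s_1$. It does not contain $\Pi$ and satisfies the assumptions of the lemma with the same $v$, so the induction applies.

{\bf Case 2.} \emph{One of these degrees, say that of $\Gamma_1$, exceeds $0.01$.} By Lemma \ref{book} (d), the contiguity arc on $s_1$ is longer than $P/102$. If $\Gamma_2$ were present, the ends of $p$ would be joined by a path of length at most $|s_1|+|s_2|+P$. This would give $|p|\le1030(|s_1|+|s_2|)$, contrary to the existence of $v$. So $\Gamma_2$ is absent.

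Consider the arc of $\Pi$ between consecutive contiguity arcs that faces $s_2$. Together with the two adjacent side arcs it forms a path of length less than $(\gamma+2\zeta)P<2\gamma P$. One end of this path is on $p$, or on $s_1$ if $\Gamma_p$ is absent. The other end is on $t$, or on $s_1$ if $\Gamma_t$ is absent. Extending it along $s_1$ when necessary, we obtain a path $s_1'$ from $t$ to $p$ that separates $\Pi$ from $s_2$. Let $\sigma$ be the length of the part of $s_1$ bypassed by $s_1'$. This part contains the contiguity arc, so $\sigma>P/102$ and
\[
|s_1'|\le|s_1|-\sigma+2\gamma P\le|s_1|-\sigma/2.
\]
If $\Gamma_p$ is absent, $s_1$ and $s_1'$ end at the same vertex of $p$. If it is present, their ends on $p$ are joined by a path of length at most $\sigma+P\le103\sigma$. In both cases the distance between these ends along $p$ is at most $1030\sigma\le M\sigma/2$. It follows that $v$ lies beyond the end of $s_1'$, at distance at least $M|s_1|-M\sigma/2\ge M|s_1'|$ along $p$. Apply the inductive assumption to the subdiagram between $s_1'$ and $s_2$.
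\end{proof}

\begin{lem}\label{thin}
Let $\Gamma$ be a contiguity subdiagram of a cell $\Pi$ to a section with taut label in a reduced diagram. Let $z\subseteq\partial\Pi$ and $y$ be its contiguity arcs. Then every vertex of $z$ is within distance $2M\zeta|\partial\Pi|$ of $y$ in $\Gamma$.
\end{lem}

\begin{proof}
Let $P=|\partial\Pi|$ and let $v$ be a vertex of $z$. If $v$ is within $M\zeta P$ of an end of $z$, use a side arc. Otherwise apply Lemma \ref{two} to $\Gamma$ with $p=z$ and $t=y$; this is possible because $z$ is smooth in $\Gamma$. In case (a) we are done. In case (b), the cell obtained has perimeter $P'<\zeta P$ by Lemma \ref{book} (a) and (d). Its contiguity arc on $z$ has length at most $11P'$, so $v$ is within $MP'$ of an end of this arc. From there one reaches $y$ along two side arcs and at most half of the cell. The total length is at most $(M+1)P'$.
\end{proof}

\subsection{Counting taut paths and proof of Theorem \ref{main1}}

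We now work in the Cayley graph of $B(m,n)$. Write $p_-$ and $p_+$ for the ends of a path $p$. A taut path $p$ is \emph{parallel} to a taut path $t$ if
\[
|p|\ge M\big(\dist(p_-,t_-)+\dist(p_+,t_+)\big).
\]
In this case $|p|\le11|t|$, so only finitely many paths are parallel to $t$. Let $E(t)$ be a set of vertices of minimal size that meets all of them.

For real $k\ge0$, let $f(k)$ be the least number with the following two properties:
\begin{enumerate}
\item[(i)] $|E(t)|\le f(k)$ for every taut path $t$ of length at most $k$;
\item[(ii)] for any two vertices, the taut paths of length at most $k$ joining them contain at most $f(k)$ vertices altogether.
\end{enumerate}
The function $f$ is finite and non-decreasing, and $f(k)=1$ for $k<1$. The key point is that a cell lying along a known path can be recovered from a bounded number of vertices, each of which is found at a much smaller scale. Put $\eta=10^{14}\zeta$ and $c=10^{-9}$.

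\begin{lem}\label{X}
Let $k$ be a positive integer and let $t$ be a taut path of length at most $k$. There is a set $Z(t)$ of at most $10^5k^7f(\eta k)^4$ vertices such that the following hold.
\begin{enumerate}
\item[(a)] Every taut path $p$ parallel to $t$ meets $Z(t)$.
\item[(b)] If $p$ is taut, has the same ends as $t$, and $|p|\ge2$, then some vertex of $Z(t)$ divides $p$ into two parts of length at least $c|p|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y$ be the union of the sets $E(y')$ over all subpaths $y'$ of $t^{\pm1}$ of length at most $\eta k$. Then $|Y|\le(k+1)^2f(\eta k)$. Consider a closed path labeled $A^{\pm n}$, where $A$ is a period and $n|A|\le102k$. Call it \emph{visible} if it has a taut arc with both ends in $Y$ and with length between $|A|$ and $\eta k$.

We count visible paths up to the choice of base point and orientation. There are at most $|Y|^2$ choices for the ends $a,b$ of the arc. By (ii), there are then at most $f(\eta k)$ choices for the vertex $a'$ at distance $|A|$ from $a$ along the arc. By Lemma \ref{periods} (b), the element $a^{-1}a'$ determines $A$. There remain at most $2|A|\le2k$ choices for the label read from $a$. So there are at most $2k(k+1)^4f(\eta k)^3$ visible paths.

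Let $Z(t)$ consist of the vertices of $t$ and of all the sets $E(z')$, where $z'$ is a taut arc of a visible path, with either orientation, and $|z'|\le\eta k$. A visible path has at most $204k(k+1)$ such arcs. This gives the stated bound on $|Z(t)|$.

Let $p$ be parallel to $t$. Join their corresponding ends by geodesics and fill the resulting closed path by a reduced diagram, which we map to the Cayley graph. There is a vertex $v$ of $p$ to which Lemma \ref{two} applies. In the situation of (b), we choose $v$ so that it divides $p$ into parts of length at least $|p|/3$. If $v$ is at distance zero from $t$, it belongs to $Z(t)$ and we are done. Otherwise let $\Pi$ be the cell from Lemma \ref{two} (b). Its perimeter $P$ is less than $102k$ by Lemma \ref{book} (d). Put
\[
r=\lceil2M\zeta P\rceil,\qquad h=40Mr.
\]
Our assumptions on $\zeta$ imply that $P/n\le h\le10^{-6}P$ and $11h\le\eta k$.

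Let $\Gamma$ be either of the two contiguity subdiagrams of $\Pi$, with contiguity arcs $z\subseteq\partial\Pi$ and $y$. Let $z'$ be a subarc of $z$ of length $h$. By Lemma \ref{thin}, there is a subpath $y'$ of $y^{\pm1}$ whose ends are within $r$ of the corresponding ends of $z'$ in $\Gamma$. Both $y'$ and $z'$ have taut labels, the latter by Lemma \ref{periods} (a). Hence
\[
2Mr\le h/10-2r\le|y'|\le10(h+2r)\le11h.
\]
Thus the images of $y'$ and $z'$ are parallel to each other. In particular, $z'$ meets $E(y')$ and $y'$ meets $E(z')$.

First apply this to the subdiagram between $\Pi$ and $t$. Take three consecutive subarcs of $z$ of length $h$. The first and the third meet $Y$. This gives an arc of $\Pi$ with ends in $Y$ and length between $h$ and $3h$, which is taut by Lemma \ref{periods} (a). So the image of $\partial\Pi$ is visible.

Now let $\Gamma$ be the subdiagram between $\Pi$ and $p$, and let $z'$ contain a middle vertex of $z$. Then $y'$ has a vertex $u$ whose image lies in $E(z')\subseteq Z(t)$. This proves (a).

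It remains to locate $u$. In $\Gamma$ it is within $13h$ of the middle vertex of $z$. Since $z$ is taut in $\Gamma$ and $|z|\ge P/100$, the middle vertex is at distance at least $P/3000$ from the ends of $z$. So the distance from $u$ to the ends of $y$ is at least $P/3000-13h-\zeta P\ge10^{-4}P$. On the other hand, $|y|\le11P$, so $u$ is within $2MP$ of $v$ along $p$. In the situation of (b), both parts into which $u$ divides $p$ therefore have length at least
\[
\max\{10^{-4}P,\ |p|/3-2MP\}\ge c|p|.
\]
For the last inequality, use the first term if $P\ge10^{-5}|p|$ and the second term otherwise.
\end{proof}

\begin{proof}[Proof of Proposition \ref{burn}]
By Lemma \ref{X} (a), $|E(t)|\le|Z(t)|$. Next let $t$ be a geodesic between two vertices at distance at most $k$. By Lemma \ref{X} (b), the taut paths of length at most $k$ between these vertices contain at most $2+2|Z(t)|f((1-c)k)$ vertices altogether. Consequently,
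\[
f(k)\le4\cdot10^5k^7\,f(\eta k)^4\,f((1-c)k)\qquad(k=1,2,\dots).
\]
Our choice of $\zeta$ gives $4\sqrt\eta+\sqrt{1-c}\le1-c/4$. Choose an absolute constant $D$ such that $\log(4\cdot10^5k^7)\le cD\sqrt k/4$ for all $k\ge1$. Induction on $k$ then yields
\[
\log f(k)\le D\sqrt k.
\]

Write $T=T_{B(m,n),S}$. Cutting a taut path at a middle vertex, we get
\[
T(k)\le f(k)\,T(\lfloor k/2\rfloor)\,T(\lceil k/2\rceil)\qquad(k\ge2).
\]
We have $T(0)=T(1)=1$, and $\sqrt{\lfloor k/2\rfloor}+\sqrt{\lceil k/2\rceil}\ge\frac43\sqrt k$ for $k\ge2$. A second induction gives $\log T(k)\le3D(k-\sqrt k)$. We can take $K=\exp(3D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} and Corollary \ref{llt}]
By Propositions \ref{burn} and \ref{taut}, there is $m_0$ such that Theorem \ref{crit} applies to the standard generating set of $B(m,n)$ for every finite $m\ge m_0$. Part (b) of that theorem gives Corollary \ref{llt}, and part (a) gives a free Haar pair in $\Cr(B(m_0,n))$.

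For any $m\ge2$, the group $B(m,n)$ contains $B(2,n)$. The latter contains a free Burnside group of exponent $n$ and infinite rank \cite{Shi} (see also \cite[Corollary 3.20]{OO}), and hence contains $B(m_0,n)$. An inclusion of groups induces a trace preserving inclusion of their reduced $C^\ast$-algebras, so the theorem follows.
\end{proof}

\section{Limits of hyperbolic groups}

\subsection{Taut words in small cancellation quotients}

A word is \emph{$(\lambda,c)$-quasi-geodesic} in $G$ if each of its subwords $u$ satisfies $|u|_S\ge\lambda|u|-c$. Let $\overline G$ be the quotient of $G$ by a set of additional relators $\mathcal R$. In a diagram over $\overline G$, an \emph{$\e$-contiguity subdiagram} of an $\mathcal R$-cell $\Pi$ to a section contains no $\mathcal R$-cells and is bounded by an arc $z$ of $\Pi$, a subpath $y$ of the section, and two paths of length at most $\e$. Its degree is again $|z|/|\partial\Pi|$. The constants $c$ and $\e$ in this section are unrelated to those of Section 3.

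We use Olshanskii's small cancellation theory over hyperbolic groups in the following form.

\begin{thm}[\cite{Ols93}]\label{sct}
Let $G$ be a torsion free hyperbolic group with a generating set $S$, let $H\le G$ be a non-cyclic subgroup, and let $\Omega\subseteq G$ be finite. There are constants $\lambda\in(0,1]$ and $c,\e,r\ge0$ such that for every $\rho$ one can find a set $\mathcal R$ of at most $r$ words with the following properties.
\begin{enumerate}
\item[(a)] The words in $\mathcal R$ have length at least $\rho$, and their cyclic shifts are $(\lambda,c)$-quasi-geodesic in $G$.
\item[(b)] The quotient $\overline G$ is non-cyclic, torsion free, and hyperbolic. The map $G\to\overline G$ is surjective on $H$ and injective on $\Omega$. It takes the centralizer of every $a\in\Omega$ onto the centralizer of the image of $a$.
\item[(c)] Suppose that two words are taut in $G$ and are equal in $\overline G$ but not in $G$. Then they label the sections $p$ and $t$ of a diagram with boundary $pt^{-1}$ in which some $\mathcal R$-cell has disjoint $\e$-contiguity subdiagrams to $p$ and $t$ (one of them may be absent) of total degree greater than $1-\lambda/100$.
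\end{enumerate}
\end{thm}

Part (b) is \cite[Theorem 2]{Ols93}, and (a) describes the relators used in its proof; see Lemmas 4.1 and 4.2 there. Part (c) is the Greendlinger-type Lemma 6.6 of that paper. To apply it, one takes $\lambda\le1/10$ and then chooses the small cancellation parameter $\mu$ so that $23\mu<\lambda/100$.

\begin{lem}\label{step}
In the setting of Theorem \ref{sct}, suppose that $S\cup\{1\}\subseteq\Omega$ and $T_{G,S}(k)\le K^k$ for all $k$. Let $K'>K$. If $\rho$ is large enough, then $T_{\overline G,S}(k)\le(K')^k$ for all $k$.
\end{lem}

\begin{proof}
All constants in this proof are independent of $\rho$. Fix a geodesic $t$ in the Cayley graph of $\overline G$, and let $p$ be a taut path of length $k$ with the same ends. The labels of $p$ and $t$ are also taut in $G$. There are at most $K^k$ paths $p$ for which these labels are equal in $G$.

For any other $p$, take the cell $\Pi$ given by Theorem \ref{sct} (c), and let $P\ge\rho$ be its perimeter. Suppose that one of its contiguity subdiagrams has degree $\psi$ and contiguity arc $y$ on the section. This subdiagram is a diagram over $G$, and $y$ is taut in $\overline G$. Hence
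\[
\lambda\psi P-c-2\e\le|y|\le10\big((1-\psi)P+2\e\big).
\]
For large $\rho$ this gives $\psi\le1-\lambda/12$. It follows that both subdiagrams are present and have degree at least $\lambda/20$. In particular, the arc $y$ on $p$ has length at least $\lambda^2P/30$.

Let $u$ be a middle vertex of $y$, and let $j$ be its distance along $p$ from the nearest end of $p$. Then
\[
k/2\ge j\ge\lambda^2P/100\ge j_0,\qquad\text{where }j_0=\lambda^2\rho/100.
\]
By the stability of quasi-geodesics in the hyperbolic group $G$, the vertex $u$ is within a constant distance $D$ of the image of $\partial\Pi$. Thus $u$ can be reached from a vertex $o$ of $t$ by reading three words in succession: a word of length at most $\e$, a subword of a cyclic shift of a relator from $\mathcal R^{\pm1}$ whose length is $P\le100j/\lambda^2$, and a word of length at most $D$. There are $O(j^2)$ such triples. The vertex $o$ is within $j+\e+P+D$ of an end of the geodesic $t$, so there are $O(j)$ choices for it.

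For given $j$, there are therefore $O(j^3)$ possibilities for $u$ and its position on $p$. Writing $T=T_{\overline G,S}$, we obtain a constant $C$ such that
\[
T(k)\le K^k+C\sum_{j_0\le j\le k/2}j^3\,T(j)\,T(k-j).
\]
In particular, $T(k)\le K^k$ for $k<j_0$. Choose $\rho$ so large that $K^k\le\frac12(K')^kk^{-5}$ for all $k\ge j_0$ and $32C\sum_{j\ge j_0}j^{-2}\le\frac12$. Since $(k-j)^{-5}\le32k^{-5}$ for $j\le k/2$, induction gives $T(k)\le(K')^kk^{-5}$ for all $k\ge j_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

We follow the construction of Tarski monsters in \cite{Ols93} and keep track of taut words.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $H$ be a non-cyclic torsion free hyperbolic group with a generating set $S_H$, and put $K=|S_H|+1$. Let $G_0=H\ast F_m$, and let $S$ consist of $S_H$, a basis of the free group $F_m$, and the inverses of the basis elements. Choose $m$ so that $|S|\ge N_0(2K)$, where $N_0$ is given by Proposition \ref{taut}.

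Every edge of the Cayley graph of $G_0$ with label in $S\setminus S_H$ separates the graph. Taut paths have no repeated vertices, so all taut paths between two given vertices pass through the same sequence of such edges. The label of such a path can therefore be recovered after all its letters from $S\setminus S_H$ are replaced by one new symbol. Hence $T_{G_0,S}(k)\le K^k$ for all $k$.

List the subgroup $H$ and all two-generated subgroups of $G_0$ as $H_1=H,H_2,H_3,\dots$, and choose numbers $K=K_0<K_1<K_2<\dots<2K$. We construct epimorphisms of non-cyclic torsion free hyperbolic groups
\[
G_0\to G_1\to G_2\to\cdots
\]
such that $T_{G_i,S}(k)\le K_i^k$ for all $k$. If the image of $H_i$ in $G_{i-1}$ is cyclic, let $G_i=G_{i-1}$. Otherwise apply Theorem \ref{sct} and Lemma \ref{step} to this image, taking for $\Omega$ the ball of radius $i$ in $G_{i-1}$. Let $G$ be the limit of the sequence.

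The group $G$ is torsion free and is a quotient of $H$. Any two of its elements either commute or generate $G$, so every proper subgroup is abelian. Let $a\in G\setminus\{1\}$, and fix a word representing $a$. From some step on, the element represented by this word belongs to $\Omega$. Every commutation relation of $G$ already holds in some $G_i$. By Theorem \ref{sct} (b), the centralizer of $a$ is therefore the image of the centralizer of a non-trivial element in a torsion free hyperbolic group, and so it is cyclic. Thus all proper subgroups of $G$ are cyclic.

Finally, $S\cup\{1\}$ maps injectively to $G$. A word that is taut in $G$ is taut in every $G_i$, and finitely many words that are equal in $G$ are equal in some $G_i$. Hence $T_{G,S}(k)\le(2K)^k$ for all $k$. By Proposition \ref{taut} and Theorem \ref{crit}, $\Cr(G)$ contains a free Haar pair.
\end{proof}

\begin{thebibliography}{99}

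\bibitem{A} S.I. Adyan, Random walks on free periodic groups, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{46} (1982), 1139--1149.

\bibitem{An} M. Anshelevich, Appell polynomials and their relatives, \emph{Int. Math. Res. Not.} (2004), no. 65, 3469--3531.

\bibitem{BV} H. Bercovici, D. Voiculescu, Superconvergence to the central limit and failure of the Cram\'er theorem for free random variables, \emph{Probab. Theory Related Fields} \textbf{103} (1995), 215--222.

\bibitem{BHI} L. Bowen, D. Hoff, A. Ioana, von Neumann's problem and extensions of non-amenable equivalence relations, \emph{Groups Geom. Dyn.} \textbf{12} (2018), 399--448.

\bibitem{CSV} L. Carlitz, R. Scoville, T. Vaughan, Enumeration of pairs of sequences by rises, falls and levels, \emph{Manuscripta Math.} \textbf{19} (1976), 211--243.

\bibitem{Cas} A. Cascioli, $C^\ast$-selflessness for free Burnside groups, arXiv:2611.17285.

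\bibitem{DGS} Y. Dabrowski, A. Guionnet, D. Shlyakhtenko, Free transport for convex potentials, \emph{New Zealand J. Math.} \textbf{52} (2021), 259--359.

\bibitem{GL} D. Gaboriau, R. Lyons, A measurable-group-theoretic solution to von Neumann's problem, \emph{Invent. Math.} \textbf{177} (2009), 533--540.

\bibitem{Gou} S. Gou\"ezel, Local limit theorem for symmetric random walks in Gromov-hyperbolic groups, \emph{J. Amer. Math. Soc.} \textbf{27} (2014), 893--928.

\bibitem{GS} A. Guionnet, D. Shlyakhtenko, Free monotone transport, \emph{Invent. Math.} \textbf{197} (2014), 613--661.

\bibitem{Iva} S.V. Ivanov, On subgroups of free Burnside groups of large odd exponent, \emph{Illinois J. Math.} \textbf{47} (2003), 299--304.

\bibitem{Lyo} R. Lyons, Phase transitions on nonamenable graphs, \emph{J. Math. Phys.} \textbf{41} (2000), 1099--1126.

\bibitem{NS} A. Nica, R. Speicher, \emph{Lectures on the combinatorics of free probability}, Cambridge Univ. Press, 2006.

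\bibitem{Ols80} A.Yu. Olshanskii, On the question of the existence of an invariant mean on a group, \emph{Uspekhi Mat. Nauk} \textbf{35} (1980), no. 4, 199--200.

\bibitem{book} A.Yu. Olshanskii, \emph{Geometry of defining relations in groups}, Kluwer, Dordrecht, 1991.

\bibitem{Ols93} A.Yu. Olshanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, \emph{Internat. J. Algebra Comput.} \textbf{3} (1993), 365--409.

\bibitem{OO} A.Yu. Olshanskii, D.V. Osin, $C^\ast$-simple groups without free subgroups, \emph{Groups Geom. Dyn.} \textbf{8} (2014), 933--983.

\bibitem{OS} A.Yu. Olshanskii, M.V. Sapir, Non-amenable finitely presented torsion-by-cyclic groups, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{96} (2002), 43--169.

\bibitem{OV} F. Otto, C. Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, \emph{J. Funct. Anal.} \textbf{173} (2000), 361--400.

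\bibitem{Pop} S. Popa, Free-independent sequences in type $\mathrm{II}_1$ factors and related problems, \emph{Ast\'erisque} \textbf{232} (1995), 187--202.

\bibitem{Shi} V.L. Shirvanyan, Embedding the group $B(\infty,n)$ in the group $B(2,n)$, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{40} (1976), 190--208.

\end{thebibliography}

\end{document}
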